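\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\avg}{avg}
\newcommand{\dd}{\mathrm d}
\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\A}{\mathbf A}
\newcommand{\cc}{\mathsf c}
\newcommand{\vv}{\mathsf v}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\oL}{\mathcal L}
\newcommand{\oW}{\mathcal W}
\newcommand{\bx}{\mathbf x}
\newcommand{\uchi}{\underline\chi}

\title[Central limit theorem for the transport cost]{Central limit theorem for the optimal transport cost of determinantal point processes on complex manifolds}
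\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\oL$ be a positive line bundle on a compact complex manifold of dimension $d$, and let $N$ points be drawn from the Bergman determinantal point process of $\oL^n$. We study the quadratic Wasserstein cost between their empirical measure and the volume form. Its expectation is asymptotic to $m_d/n$ and its variance to $\sigma_d^2/(n^2N)$, where the positive constants $m_d,\sigma_d$ depend only on $d$. The normalized cost converges to a Gaussian, with all moments. This includes the spherical ensemble of random matrix theory. The proof replaces the cost by a local statistic with nearly the same gradient, and bounds the cumulants of that statistic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The optimal matching problem asks how much it costs to move a random cloud of points onto the uniform measure. For independent points in a square, the order of magnitude and its logarithmic correction were found by Ajtai--Koml\'os--Tusn\'ady \cite{AKT}. Limiting constants came much later, from Ambrosio--Stra--Trevisan \cite{AST} on surfaces and from Goldman--Trevisan \cite{GT} in higher dimension.

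For two measures $\nu,\mu$ of equal mass on a Riemannian manifold, the cost of exponent $q$ is
$$W_q^q(\nu,\mu):=\min_\pi\int\dist(y,x)^q\,\dd\pi(y,x),$$
where $\pi$ runs over the measures with marginals $\nu$ and $\mu$. Our subject is the case $q=2$, for points which repel each other.

The basic example is the spherical ensemble. Take the eigenvalues of $A^{-1}B$, where $A,B$ are independent $N\times N$ complex Ginibre matrices, and project them stereographically to the sphere. They form a determinantal point process with density proportional to $\prod_{j<k}\|x_j-x_k\|^2$, see \cite{Kri}. The expected quadratic cost of the empirical measure is of order $1/N$, with no logarithm \cite{BGM}. To our knowledge, it has remained open whether $N$ times this expectation converges, and what the size and the law of the fluctuations are.

\medskip

Berman \cite{Ber} placed this example in the family of \emph{Bergman determinantal point processes} on polarized manifolds. On Riemann surfaces, Wu \cite{Wu} recently proved a central limit theorem for their Green energy. That energy is the formal linearization of the quadratic cost \cite{CLPS,AST}. For repelling points, however, the cost comes from the scale of the distance between neighbours, where the linearization is not accurate.

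In this paper we answer both questions for the cost itself, for all Bergman processes and in every dimension.

\medskip

Let $X$ be a compact connected complex manifold of dimension $d\geq1$, and let $\oL$ be a Hermitian holomorphic line bundle whose Chern form $\omega$ is positive. We give $X$ the K\"ahler metric of $\omega$, with the convention that $\frac i2\sum\dd z_j\wedge\dd\overline z_j$ is the Euclidean metric. Let $s_1,\dots,s_N$ be an orthonormal basis of $H^0(X,\oL^n)$, so that $N=N_n\simeq n^d$. The Bergman process is the random point $\bx=(x_1,\dots,x_N)\in X^N$ whose density with respect to the volume is proportional to $|\det(s_j(x_k))|^2$. Its \emph{transport cost} is
$$\oW_n:=W_2^2\Big(\frac{\omega^d}{\int_X\omega^d},\ \frac1N\sum_{j=1}^N\delta_{x_j}\Big).$$

\begin{theorem}\label{thm-main}
There are constants $m_d,\sigma_d\in(0,\infty)$, depending only on $d$, such that as $n\to\infty$,
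$$\frac{\oW_n-\E(\oW_n)}{\sqrt{\Var(\oW_n)}}\longrightarrow\mathcal N(0,1)\quad\text{in law and with all moments},$$
with
$$\E(\oW_n)=\frac{m_d+o(1)}{n}\qquad\text{and}\qquad\Var(\oW_n)=\frac{\sigma_d^2+o(1)}{n^2N}.$$
\end{theorem}

The spherical ensemble is the case $X=\mathbb P^1$, $\oL=\mathcal O(1)$, $N=n+1$. On the sphere of area one, its cost is therefore asymptotic to $m_1/N$ and has Gaussian fluctuations of size $\sigma_1N^{-3/2}$.

In \cite{Wu}, a long-range statistic is controlled in two steps. First, the reproducing property of the Bergman kernel lets the Green function enter the cumulants only through differences, and its mixed second differences decay. Second, the exponential decay of the kernel bounds the connected terms along a spanning tree. The transport cost is not a pair statistic, so we need a tool for arbitrary functionals. We use a Poincar\'e inequality at the microscopic scale (Proposition \ref{prop-poincare}). Applied to the Green function, it bounds the electric field of the points. Applied to the cost, it reduces the theorem to approximating the \emph{gradient} of the cost by the gradient of a local statistic. We then treat that statistic by the method of cumulants, as \cite{Wu} does for the Green energy.

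Most of the work lies in the approximation, since moving one point changes the optimal plan everywhere. We show that the optimal displacement has a moment of order $p>2$, that the potential grows sublinearly, and that the optimal plan therefore agrees on most of a large ball with a plan determined by the points in that ball. A separate argument on close pairs of points shows that the variance does not degenerate.

\medskip

Several tools are borrowed. The Poincar\'e inequality expresses the spectral gap of a filled lowest Landau level, and we claim no novelty for it. Smoothing by the heat flow follows \cite{AST,Led,Pey}. The proof of higher integrability adapts the Lipschitz truncation method of Lewis \cite{Lew}. Transport with a reservoir on the boundary appears in \cite{BB,FG}, and the cumulant bound for local statistics follows \cite{NS,BYY}. Large-scale linearization of optimal transport was developed by Goldman--Huesmann--Otto \cite{GHO}, and stationary optimal plans by Huesmann--Sturm \cite{HS}.

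The closest earlier results on the transport of repelling points give the order of magnitude of the cost. See \cite{Pro,Jal} for the Ginibre ensemble, \cite{BGM} for the sphere, and \cite{BDG,HL,LY} for hyperuniform processes. The central limit theorems of \cite{BYY,CXY} cover nonlinear statistics of determinantal processes, but require a stabilization property which is not known for optimal transport. For independent points, the theorem of del Barrio--Loubes \cite{dBL} gives a degenerate limit when the target is the law of the sample.

\medskip

\noindent\textbf{Some notation.}
Put $D:=2d$. From now on, all distances, gradients and balls $B(x,r)$ refer to the \emph{rescaled} metric $n\omega$, whose diameter and injectivity radius are $\simeq\sqrt n$. Let $\nu$ be the multiple of its volume measure with total mass $N$. By Riemann--Roch, the factor is $1+O(1/n)$. We set
$$\mu:=\sum_{j=1}^N\delta_{x_j},\qquad\cc(y,x):=\tfrac12\dist(y,x)^2,\qquad F(\bx):=\tfrac12W_2^2(\nu,\mu)=\tfrac12nN\,\oW_n.$$
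Norms $\|\cdot\|_q$ and averages $\avg_B$ are taken with respect to $\nu$. The constants $c,C$ and those implied by $\lesssim,\simeq$ depend only on $(X,\oL)$, unless a subscript says otherwise. The integer $n$ is always large in terms of the parameters fixed before it.

\section{Auxiliary estimates for optimal transport}\label{sec-aux}

This section is deterministic: $x_1,\dots,x_N$ are arbitrary distinct points. We use four standard facts about compact manifolds (see \cite{HK} for the first two). Their constants are not affected by rescaling the metric.

\begin{itemize}
\item[(G1)] We have $\nu(B(x,r))\simeq r^D$ for $r$ up to the diameter. The maximal operator $Mf(x):=\sup_r\avg_{B(x,r)}|f|$ is bounded on $L^q$, uniformly for $2\leq q\leq3$.
\item[(G2)] For Lipschitz $f$, we have $\avg_{B(x,r)}|f-f(x)|\lesssim r\,M|\nabla f|(x)$ and
$$|f(x)-f(y)|\lesssim\dist(x,y)\big(M|\nabla f|(x)+M|\nabla f|(y)\big).$$
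\item[(G3)] There is $\Lambda>0$ such that $s\mapsto\cc(y,\exp_x(s\theta))-\Lambda s^2/2$ is concave for all $x,y$ and all unit vectors $\theta$.
\item[(G4)] The kernel $p_t$ of $P_t=e^{t\Delta}$ with respect to $\nu$ satisfies
$$|\nabla_x^a\nabla_y^bp_t(x,y)|\lesssim t^{-(D+a+b)/2}e^{-c\dist(x,y)^2/t}$$
for $1\leq a+b\leq2$ and all $t>0$, and for $a=b=0$ and $t\leq n$.
\end{itemize}

By duality and McCann's theorem \cite{McC}, there are numbers $\psi_j$ with the following properties. Put
$$\varphi(y):=\max_j\big(\psi_j-\cc(y,x_j)\big),\qquad\gamma(y,x_j):=\cc(y,x_j)+\varphi(y)-\psi_j\geq0.$$
The \emph{cells} $V_j:=\{\gamma(\cdot,x_j)=0\}$ have measure one and partition $X$ up to a null set. The unique optimal plan $\pi$ is induced by the map $T$ equal to $x_j$ on $V_j$, and $Ty=\exp_y\nabla\varphi(y)$ almost everywhere. Define
$$\ell(y):=\dist(y,Ty)=|\nabla\varphi(y)|,\qquad\fg:=M\ell,$$
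so that $\ell\leq\fg$ almost everywhere. Since $\gamma(x_j,x_j)\geq0$, we have $\psi_j\leq\varphi(x_j)$, and hence
\begin{equation}\label{eq-gain}
\varphi(Ty)-\varphi(y)\geq\tfrac12\ell(y)^2.
\end{equation}

The function $F$ is symmetric and Lipschitz on $X^N$. Moving the points while keeping the cells fixed gives a differentiable upper bound which touches $F$. Thus, wherever $F$ is differentiable,
\begin{equation}\label{eq-grad}
\nabla_jF=\int_{V_j}\nabla_x\cc(y,x_j)\,\dd\nu(y),\qquad|\nabla F|^2\leq\|\ell\|_2^2=2F.
\end{equation}

\begin{lemma}\label{lem-slow}
For all $x,y\in X$ and $r=\dist(x,y)$,
$$\fg(x)\lesssim\fg(y)+r,\qquad|\varphi(x)-\varphi(y)|\leq\tfrac18r^2+C\fg(y)^2.$$
In particular, for almost every $y$, we have $\fg\lesssim\fg(y)$ on the geodesic from $y$ to $Ty$.
\end{lemma}

\begin{proof}
Let $\varphi$ be differentiable at $z$, and let $\theta$ be a unit vector making an angle at most $\pi/3$ with $\nabla\varphi(z)$. By (G3), the function $s\mapsto\varphi(\exp_z(s\theta))+\Lambda s^2/2$ is convex. So $|\nabla\varphi|\geq\ell(z)/2-\Lambda s$ at every point $\exp_z(s\theta)$ of differentiability. These points fill a fixed proportion of $B(z,s')$ when $s'$ is less than half the injectivity radius. Hence
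$$\ell(z)\lesssim s'+\avg_{B(z,s')}\ell.$$
For larger $s'$ this is trivial, because $\ell$ is bounded by the diameter. Take $s'=\epsilon r$ with $0<\epsilon\leq1$ and use (G1). We get
\begin{equation}\label{eq-sup}
\ell\leq C\epsilon r+C\epsilon^{-D}\fg(y)\quad\text{almost everywhere on }B(y,2r).
\end{equation}

With $\epsilon=1$, this bounds the averages of $\ell$ on $B(x,s)$ for $s<r$. For $s\geq r$, use $B(x,s)\subset B(y,2s)$. This proves the first inequality. Estimate \eqref{eq-sup} is also a Lipschitz bound for $\varphi$ along the geodesic from $y$ to $x$. A small fixed $\epsilon$ and Young's inequality give the second inequality.
\end{proof}

The next result says that the map which is optimal for the exponent $2$ is, up to a constant, optimal for a larger exponent.

\begin{proposition}\label{prop-meyers}
There is $p\in(2,3]$, depending only on $(X,\omega)$, such that $\|\fg\|_p\lesssim W_p(\nu,\mu)$.
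\end{proposition}

\begin{proof}
Let $\pi'$ be any plan between $\nu$ and $\mu$, and write $\ell':=\dist(y,x)$. For $\lambda>0$, (G2) shows that $\varphi$ is $C\lambda$-Lipschitz on $\{\fg\leq\lambda\}$. Extend this restriction to a $C\lambda$-Lipschitz function $\varphi_\lambda$ on $X$, and put $f:=\varphi-\varphi_\lambda$. The two plans have the same marginals, so
$$\int\big(f(Ty)-f(y)\big)\,\dd\nu(y)=\int\big(f(x)-f(y)\big)\,\dd\pi'(y,x).$$

By Lemma \ref{lem-slow}, there is $c_0>0$ such that the left integrand vanishes when $\fg(y)\leq c_0\lambda$, and the right one vanishes when $\fg(y)+\ell'\leq c_0\lambda$. Elsewhere, the left integrand is at least $\ell^2/2-C\lambda\ell$ by \eqref{eq-gain}. The right one is at most $C\ell'(\fg(y)+\ell')$ by (G2) and Lemma \ref{lem-slow}. Therefore
$$\int_{\fg>c_0\lambda}\big(\tfrac12\ell^2-C\lambda\ell\big)\,\dd\nu\leq C\int_{\fg(y)+\ell'>c_0\lambda}\ell'\,(\fg(y)+\ell')\,\dd\pi'.$$
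For $0<\epsilon\leq1$, multiply by $\epsilon c_0^\epsilon\lambda^{\epsilon-1}$ and integrate over $\lambda>0$:
$$\frac12\int\ell^2\fg^\epsilon\,\dd\nu\leq C\epsilon\int\ell\,\fg^{1+\epsilon}\,\dd\nu+C\int\ell'\,(\fg(y)+\ell')^{1+\epsilon}\,\dd\pi'.$$

Put $p:=2+\epsilon$, $U:=\|\ell\|_p<\infty$ and $U':=\|\ell'\|_{L^p(\pi')}$. Since $\ell\leq\fg$ and $\|\fg\|_p\lesssim U$, H\"older's inequality gives
$$U^p\leq C\epsilon U^p+CU'(U+U')^{p-1},$$
with $C$ independent of $\epsilon$. Fix $\epsilon$ with $C\epsilon\leq1/2$. Then $U\lesssim U'$, and we minimize over $\pi'$.
\end{proof}

We keep this $p$ for the rest of the paper. Define the smoothed \emph{electric field} by
$$\mathcal E_t:=\nabla\int_t^\infty P_s(\mu-\nu)\,\dd s,\qquad\text{so that}\qquad-\operatorname{div}\mathcal E_t=P_t(\mu-\nu).$$

\begin{lemma}\label{lem-lin}
For $t>0$, we have $\|\nabla P_t\varphi\|_2^2\leq\|\mathcal E_t\|_2^2+Ct^{1-p/2}\|\fg\|_p^p$.
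\end{lemma}

\begin{proof}
Let $f:=P_{2t}\varphi$. Writing $\nabla^kf(x)=\int\nabla_x^kp_{2t}(x,y)(\varphi(y)-\varphi(x))\,\dd\nu(y)$, we deduce from (G2) and (G4) that $|\nabla f|\lesssim\fg$ and $|\nabla^2f|\lesssim t^{-1/2}\fg$. Put
$$\mathcal R(y):=f(Ty)-f(y)-\langle\nabla f(y),\nabla\varphi(y)\rangle.$$
Taylor's formula along the geodesic from $y$ to $Ty$ and Lemma \ref{lem-slow} give
$$|\mathcal R|\lesssim\min(\fg^2,t^{-1/2}\fg^3)\leq t^{1-p/2}\fg^p.$$
On the other hand,
$$\|\nabla P_t\varphi\|_2^2+\int\mathcal R\,\dd\nu=\int f\,\dd(\mu-\nu)=\int\langle\nabla P_t\varphi,\mathcal E_t\rangle\,\dd\nu\leq\tfrac12\|\nabla P_t\varphi\|_2^2+\tfrac12\|\mathcal E_t\|_2^2.$$
The lemma follows.
\end{proof}

\begin{lemma}\label{lem-slab}
Fix $A\geq1$. If $0<\dist(x,x')\leq2A$ and $I$ is an interval, then
$$\nu\big\{y\in B(x,A):\ \cc(y,x')-\cc(y,x)\in I\big\}\leq C_A\frac{|I|}{\dist(x,x')}.$$
\end{lemma}

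\begin{proof}
In normal coordinates at $x$, the function $\cc$ converges to the Euclidean one in $\mathcal C^2$ on bounded sets as $n\to\infty$. Thus the derivative of $\cc(y,x')-\cc(y,x)$ with respect to $y$, in the direction of $x-x'$, is at least $\dist(x,x')/2$. Integrate along lines in this direction.
\end{proof}

We call the point $x_j$ \emph{$A$-confined} if $\nu(V_j\cap B(x_j,A))\geq1/2$.

\begin{lemma}\label{lem-move}
Suppose that $\int_{V_1}\fg\,\dd\nu\leq a$, where $a\geq1$. Replace $x_1$ by a point $x_1'$, distinct from $x_2,\dots,x_N$, with $\dist(x_1,x_1')\leq2$. Then $x_1'$ is $Ca$-confined in the new configuration $\bx'$.
\end{lemma}

\begin{proof}
Let $V_j'$ be the new cells, while $\varphi,\psi_j,\fg$ still refer to $\bx$. We have $F(\bx)+\int\varphi\,\dd\nu=\sum_j\psi_j$, and $\int_{V_j'}(\cc(\cdot,x_j)+\varphi)\,\dd\nu\geq\psi_j$ for $j\geq2$. Hence
$$\int_{V_1'}\big(\cc(\cdot,x_1')+\varphi\big)\,\dd\nu\leq F(\bx')-F(\bx)+\psi_1.$$
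Using the old cells for $\bx'$ gives $F(\bx')-F(\bx)\leq\int_{V_1}(2\ell+2)\,\dd\nu\leq4a$. Also $\psi_1\leq\varphi(x_1)$, and $\fg(x_1)\lesssim a$ by Lemma \ref{lem-slow}. With $r:=\dist(y,x_1)$, the same lemma gives
$$\cc(y,x_1')+\varphi(y)-\varphi(x_1)\geq\big(\tfrac14r^2-2\big)-\big(\tfrac18r^2+Ca^2\big).$$
So $\int_{V_1'}r^2\,\dd\nu\lesssim a^2$, and Markov's inequality concludes the proof.
\end{proof}

\section{Preliminaries on the Bergman kernel}

In this section we recall the properties of the kernel, and show that fluctuations are controlled by gradients.

Normalize the basis $(s_j)$ in $L^2(\nu)$, and put $\Psi:=(N!)^{-1/2}\det(s_j(x_k))$. The law of $\bx$ is $|\Psi|^2\nu^{\otimes N}$. Let $K$ be the kernel of the orthogonal projection $\Pi$ onto $H^0(X,\oL^n)$. The correlation functions with respect to $\nu$ are $\rho_m=\det(K(y_j,y_k))_{j,k\leq m}$. The following facts are known; see \cite[\S1.5, \S4.1, \S4.2]{MM} and \cite{MM2}.

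\begin{itemize}
\item[(K1)] $K(x,x)=1+O(1/n)$ and $|K(x,y)|\leq Ce^{-c\dist(x,y)}$.
\item[(K2)] In unitary normal coordinates at any sequence of points, $\rho_m(w_1,\dots,w_m)$ converges locally uniformly to $\det\big(e^{\pi(w_j\cdot\overline w_k-|w_j|^2/2-|w_k|^2/2)}\big)$.
\item[(K3)] $\|u-\Pi u\|_2\lesssim\|\dbar u\|_2$ for every Lipschitz section $u$ of $\oL^n$.
\end{itemize}

By Hadamard's inequality, $\rho_m\leq C^m$. Near any point $z$ there is a holomorphic frame of norm $\simeq1$ on $B(z,1)$. So the Cauchy estimates give, for a holomorphic section $s$ with $s(z)=0$,
\begin{equation}\label{eq-cauchy}
\int_{B(z,\delta)}|s|^2\,\dd\nu\lesssim\delta^{D+2}\int_{B(z,1)}|s|^2\,\dd\nu\qquad(0<\delta\leq1/2).
\end{equation}

\begin{proposition}\label{prop-poincare}
Let $\Phi$ and $G$ be real symmetric functions on $X^N$, with $\Phi$ Lipschitz and $G$ smooth. Then
\begin{gather}
\Var(\Phi)\lesssim\E|\nabla\Phi|^2,\label{eq-P}\\
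\big(\E\langle\nabla\Phi,\nabla G\rangle\big)^2\lesssim\Var(\Phi)\;\E\big(|\nabla G|^2+|\nabla^2G|^2\big),\label{eq-CR}
\end{gather}
where $|\nabla^2G|$ is the Hilbert--Schmidt norm.
\end{proposition}

\begin{proof}
We may assume that $\E(\Phi)=0$. Let $\Pi_j$ be the projection $\Pi$ acting on the $j$-th variable. The section $\Pi_1\cdots\Pi_N(\Phi\Psi)$ is holomorphic and antisymmetric. As $\dim H^0(X,\oL^n)=N$, it is a multiple of $\Psi$. The coefficient is $\E(\Phi)=0$. The projections commute, so $1-\Pi_1\cdots\Pi_N\leq\sum_j(1-\Pi_j)$. By (K3),
$$\Var(\Phi)=\|\Phi\Psi\|^2\leq\sum_j\|(1-\Pi_j)(\Phi\Psi)\|^2\lesssim\sum_j\|\Psi\,\dbar_j\Phi\|^2\lesssim\E|\nabla\Phi|^2.$$

For \eqref{eq-CR}, consider the form $\alpha:=\Psi\,\dbar G$. Up to a numerical factor, $\E\langle\nabla\Phi,\nabla G\rangle$ is the real part of $\langle\dbar(\Phi\Psi),\alpha\rangle=\langle\Phi\Psi,\dbar^*\alpha\rangle$. The Bochner--Kodaira formula on the K\"ahler manifold $X^N$ reads \cite[\S1.4]{MM}
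$$\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2=\|\nabla^{0,1}\alpha\|^2+\langle\Theta\alpha,\alpha\rangle.$$
Here $\Theta$ is the sum of the curvature of the bundle and the Ricci curvature. It is block diagonal, with norm bounded independently of $n$. Since $\Psi$ is holomorphic, $\nabla^{0,1}\alpha=\Psi\,\nabla^{0,1}\dbar G$. The Cauchy--Schwarz inequality now gives \eqref{eq-CR}.
\end{proof}

The electric field is a linear statistic of the first derivative of the Green function. Proposition \ref{prop-poincare} provides the second derivative, which is square integrable at large distances.

\begin{lemma}\label{lem-field}
For $t\geq1$ and $z\in X$, we have $\E|\mathcal E_t(z)|^4\lesssim t^{-D}+n^{-2}$.
\end{lemma}

\begin{proof}
The component of $\mathcal E_t(z)$ along a unit vector $e$ is $\int f\,\dd(\mu-\nu)$, where $f(y):=\int_t^\infty\langle\nabla_zp_s(z,y),e\rangle\,\dd s$. With $r=\dist(z,y)$, (G4) gives
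$$|f(y)|\lesssim(t+r^2)^{(1-D)/2},\qquad|\nabla f(y)|\lesssim(t+r^2)^{-D/2}.$$
By (K1), the mean of this component is $O(n^{-1}\|f\|_1)=O(n^{-1/2})$.

Let $\xi$ be its centered version and let $Y:=\int|\nabla f|^2\,\dd\mu$. As $\rho_1$ and $\rho_2$ are bounded, $\E(Y^2)\lesssim\|\nabla f\|_2^4+\|\nabla f\|_4^4\lesssim t^{-D}$. Applying \eqref{eq-P} to $\xi$ and to $\xi^2$, we get $\E(\xi^2)\lesssim t^{-D/2}$ and
$$\E(\xi^4)\leq\E(\xi^2)^2+C\,\E(\xi^2Y)\lesssim t^{-D}+t^{-D/2}\,\E(\xi^4)^{1/2}.$$
Hence $\E(\xi^4)\lesssim t^{-D}$.
\end{proof}

\section{Expectation and Variance}

We now determine the order of magnitude of the first two moments of $F$. The limits will be obtained in Section \ref{sec-main}.

\begin{theorem}\label{thm-mean}
We have $\E\|\fg\|_p^p\lesssim N$ and $\E(F)\simeq N$. Moreover, for each fixed $t\geq1$,
$$\E\|\nabla P_t\varphi\|_2^2\lesssim t^{1-p/2}N.$$
\end{theorem}

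\begin{proof}
By (G4), $W_4^4(P_1\mu,\mu)\lesssim N$. The positive densities $\varrho_s:=1-s+sP_1\mu$ satisfy $\partial_s\varrho_s+\operatorname{div}\mathcal E_1=0$. So the flow of $\mathcal E_1/\varrho_s$ carries $\nu$ to $P_1\mu$. Since $\varrho_s\geq1-s$,
$$W_4(\nu,P_1\mu)\leq\int_0^1\Big(\int|\mathcal E_1|^4\varrho_s^{-3}\,\dd\nu\Big)^{1/4}\dd s\leq4\|\mathcal E_1\|_4.$$
Lemma \ref{lem-field} gives $\E\,W_4^4(\nu,\mu)\lesssim N$. As $W_p^p\leq N+W_4^4$, Proposition \ref{prop-meyers} yields $\E\|\fg\|_p^p\lesssim N$, and in particular $\E(F)\lesssim N$. Conversely, $F\gtrsim N$ because each cell has measure one. The last assertion follows from Lemmas \ref{lem-lin} and \ref{lem-field}.
\end{proof}

\begin{theorem}\label{thm-var}
We have $\Var(F)\simeq N$, and $\E|F-\E(F)|^k\leq C_kN^{k/2}$ for every $k\geq1$.
\end{theorem}

\begin{proof}[Proof of the upper bounds]
Let $Y:=(F-\E(F))/\sqrt N$. By \eqref{eq-grad}, $|\nabla Y|^2\leq2F/N\lesssim1+|Y|$. Inequality \eqref{eq-P}, applied to $Y^k$, gives
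$$\E(Y^{2k})\leq\E(Y^k)^2+C_k\,\E\big(Y^{2k-2}(1+|Y|)\big).$$
We conclude by Young's inequality and induction on $k$, starting from $\E(Y)=0$.
\end{proof}

For the lower bound, we test $F$ against a statistic which counts close pairs. Write $r_{ij}:=\dist(x_i,x_j)$. All sums and counts below are over ordered pairs with $i\neq j$. By (K2), $\rho_2$ converges to $1-e^{-\pi r^2}$. So for fixed $0<\delta<1/4$,
\begin{equation}\label{eq-pairs}
\E\,\#\{r_{ij}\leq2\delta\}\lesssim\delta^{D+2}N,\qquad\E\,\#\{\delta/2\leq r_{ij}\leq\delta\}\gtrsim\delta^{D+2}N.
\end{equation}

\begin{lemma}\label{lem-pairs}
There is $A\geq1$, independent of $\delta$, such that
$$\E\,\#\big\{(i,j):\ \delta/2\leq r_{ij}\leq\delta,\ x_i\text{ is $A$-confined}\big\}\gtrsim\delta^{D+2}N.$$
\end{lemma}

\begin{proof}
Let $a\geq1$, and let $A=Ca$ be given by Lemma \ref{lem-move}. Call $i$ \emph{heavy} if $\int_{V_i}\fg\,\dd\nu>a$. By Theorem \ref{thm-mean}, the expected number of heavy indices is $\lesssim N/a$.

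Fix all points except $x_i$, and fix $j\neq i$. Suppose that $x_i$ fails to be $A$-confined for some position in the closed ball of radius $\delta$ around $x_j$. By Lemma \ref{lem-move}, $i$ is then heavy for almost every position of $x_i$ in $B(x_j,1)$. As a function of $x_i$, the section $\Psi$ is holomorphic and vanishes at $x_j$. So \eqref{eq-cauchy} gives
$$\E\,\#\{r_{ij}\leq\delta,\ x_i\text{ not $A$-confined}\}\lesssim\delta^{D+2}\,\E\sum_{i\text{ heavy}}\mu(B(x_i,1))\lesssim\delta^{D+2}a^{-1/2}N.$$
In the last step we used the Cauchy--Schwarz inequality and $\E\sum_i\mu(B(x_i,1))^2\lesssim N$. Take $a$ large and compare with \eqref{eq-pairs}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-var}]
Choose a smooth function $h$ with $-1\leq h'\leq0$, such that $h'=-1$ on $[0,\delta^2/2]$ and $h=0$ on $[2\delta^2,\infty)$. Put $G:=\frac12\sum_{i\neq j}h(r_{ij}^2/2)$. Then
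$$\nabla_iG=\sum_{j\neq i}|h'(r_{ij}^2/2)|\exp_{x_i}^{-1}x_j,\qquad\E\big(|\nabla G|^2+|\nabla^2G|^2\big)\leq C_\delta\,\E\sum_i\mu(B(x_i,1))^2\leq C_\delta' N.$$

Let $\Gamma_{ij}:=\int_{V_i}\gamma(y,x_j)\,\dd\nu(y)\geq0$. On $V_i$ we have $\gamma(y,x_j)=\cc(y,x_j)-\cc(y,x_i)+\psi_i-\psi_j$. By (G3) and \eqref{eq-grad},
$$\Gamma_{ij}\leq\langle\nabla_iF,\exp_{x_i}^{-1}x_j\rangle+\tfrac\Lambda2r_{ij}^2+\psi_i-\psi_j\qquad(r_{ij}\leq2\delta).$$
Multiply by $|h'(r_{ij}^2/2)|$ and sum. The terms $\psi_i-\psi_j$ cancel, and we find
$$\langle\nabla F,\nabla G\rangle\geq\sum_{r_{ij}\leq\delta}\Gamma_{ij}-2\Lambda\delta^2\,\#\{r_{ij}\leq2\delta\}.$$

Suppose that $x_i$ is $A$-confined and $r_{ij}\leq\delta$. By Lemma \ref{lem-slab}, $\gamma(\cdot,x_j)\geq c_Ar_{ij}$ on a part of $V_i\cap B(x_i,A)$ of measure at least $1/4$. Thus $\Gamma_{ij}\geq c_Ar_{ij}/4$. Lemma \ref{lem-pairs} and \eqref{eq-pairs} now give
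$$\E\langle\nabla F,\nabla G\rangle\geq\delta^{D+2}(c\delta-C\delta^2)N.$$
Fix $\delta$ small. Then \eqref{eq-CR} implies $\Var(F)\gtrsim N$.
\end{proof}

\section{Moments and Cumulants}

In this section we introduce a local version of the cost and prove that it is asymptotically Gaussian.

Fix $R\geq4$. For $z\in X$, let $B:=B(z,R)$ be the open ball and put $b:=\frac12\dist(\cdot,X\setminus B)^2$. We allow mass to be exchanged with the complement of $B$ at the price $b$. More precisely, set
\begin{equation}\label{eq-local}
f_z(\bx):=\int b\,\dd\nu+\sum_jb(x_j)+\min_\theta\sum_j\int\big(\cc(y,x_j)-b(y)-b(x_j)\big)\theta_j(y)\,\dd\nu(y).
\end{equation}
The minimum is over functions $\theta_j\geq0$ with $\sum_j\theta_j\leq1$ and $\int\theta_j\,\dd\nu\leq1$. It is attained, by weak-$*$ compactness. The formula makes sense for any finite set of points.

The bracket in \eqref{eq-local} is nonnegative if $y\notin B$ or $x_j\notin B$, so we take $\theta_j(y)=0$ there. Hence $f_z$ depends only on the points in $B$, and $0\leq f_z\leq C_R(1+\mu(B))$. As a minimum of uniformly Lipschitz functions, $f_z$ is Lipschitz on $X^N$. Let $\vv_R$ be the volume of a Euclidean ball of radius $R$ in $\C^d$, and define
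$$F_R:=\frac1{\vv_R}\int f_z\,\dd\nu(z).$$

\begin{proposition}\label{prop-local}
There are numbers $a_R$ and $s_R\geq0$, depending only on $d$ and $R$, such that
$$\frac{\E(F_R)}N\to a_R,\qquad\frac{\Var(F_R)}N\to s_R^2,\qquad\frac{F_R-\E(F_R)}{\sqrt N}\longrightarrow\mathcal N(0,s_R^2)\quad\text{in law}.$$
\end{proposition}

We first expand local functions into U-statistics. Let $\Phi$ depend only on the points in a set $U$, with $|\Phi|\leq C(1+\mu(U))^k$. Put
$$\Phi_m(y_1,\dots,y_m):=\sum_{J\subset\{1,\dots,m\}}(-1)^{m-|J|}\,\Phi(\{y_j\}_{j\in J}).$$
This function vanishes outside $U^m$ and is bounded by $C2^m(1+m)^k$. By M\"obius inversion, $\Phi$ is the sum of $\Phi_m$ over all $m$-point subsets of the configuration and all $m\geq0$. Therefore
\begin{equation}\label{eq-series}
\E(\Phi)=\sum_{m\geq0}\frac1{m!}\int_{U^m}\Phi_m\,\rho_m\,\dd\nu^{\otimes m}.
\end{equation}
The series is dominated uniformly in $n$ when $\nu(U)$ is bounded.

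\begin{lemma}\label{lem-cum}
For $k\geq2$, the joint cumulants satisfy
$$|\kappa(f_{z_1},\dots,f_{z_k})|\leq C_{k,R}\exp\Big(-\frac ck\max_j\dist(z_1,z_j)\Big).$$
\end{lemma}

\begin{proof}
Consider $m$ points and $m'$ further points, the two groups being at distance at least $r$. Multiply the two off-diagonal blocks of the matrix $(K(y_j,y_k))$ by $s\in[0,1]$. The matrix remains positive semidefinite, so its cofactors are bounded by $C^{m+m'}$. Differentiating the determinant in $s$ and using (K1), we get
$$|\rho_{m+m'}-\rho_m\rho_{m'}|\leq C^{m+m'}mm'e^{-cr}.$$
Now let $\Phi,\Phi'$ be products of at most $k$ functions $f_z$, whose sets $U,U'$ are at distance at least $r>0$. Expanding both factors as in \eqref{eq-series} gives $|\Cov(\Phi,\Phi')|\leq C_{k,R}e^{-cr}$.

Take a minimal spanning tree on $z_1,\dots,z_k$, and let $r$ be the length of its longest edge. Then $r\geq k^{-1}\max_j\dist(z_1,z_j)$. Removing this edge leaves two groups of centers at distance at least $r$. If $r\leq3R$, the claim holds because all moments are bounded. Otherwise, evaluate the second group of functions on an independent copy of the process. The joint cumulant becomes zero, while each mixed moment changes by at most $C_{k,R}e^{-cr}$. A cumulant is a polynomial in these moments, so the lemma follows.
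\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-local}]
Integrating Lemma \ref{lem-cum} gives $|\kappa_k(F_R)|\leq C_{k,R}N$ for $k\geq2$. So the cumulants of $F_R/\sqrt N$ of order $k\geq3$ tend to zero. It remains to find the first two limits.

Take unitary normal coordinates at any sequence of points $z$, and let $z'$ have a fixed coordinate $w\in\C^d$. On bounded sets, $\cc$, $b$ and the density of $\nu$ converge uniformly to their Euclidean counterparts. The admissible sets in \eqref{eq-local} are mapped into each other by factors tending to $1$. Hence, on each finite configuration, $f_{z'}$ converges to the Euclidean functional $f_w^\infty$. Let $\E_\infty$ denote expectation for the determinantal process on $\C^d$ given by (K2). By \eqref{eq-series} and dominated convergence,
$$\E(f_z)\to\E_\infty(f_0^\infty),\qquad\Cov(f_z,f_{z'})\to\Cov_\infty(f_0^\infty,f_w^\infty).$$
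Lemma \ref{lem-cum} with $k=2$ allows us to integrate over $z'$. We obtain
\begin{equation}\label{eq-const}
a_R=\frac{\E_\infty(f_0^\infty)}{\vv_R},\qquad s_R^2=\frac1{\vv_R^2}\int_{\C^d}\Cov_\infty(f_0^\infty,f_w^\infty)\,\dd w.
\end{equation}
The method of cumulants finishes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec-main}

In view of Propositions \ref{prop-poincare} and \ref{prop-local}, the main theorem rests on the following approximation.

\begin{theorem}\label{thm-approx}
We have
$$\lim_{R\to\infty}\limsup_{n\to\infty}\frac1N\Big(\E|F-F_R|+\E|\nabla F-\nabla F_R|^2\Big)=0.$$
\end{theorem}

The proof compares two measures on $X\times X$ attached to the ball $B=B(z,R)$. The first one, $\pi^B$, is the restriction of the optimal plan $\pi$ to the pairs with at least one entry in $B$.

The second one, $\pi_B$, comes from a measurably chosen minimizer $\theta$ in \eqref{eq-local}. Start with $\sum_j\theta_j\nu\otimes\delta_{x_j}$, and pair all the unused mass of $\nu|_B$ and $\mu|_B$ with nearest points of $X\setminus B$. Both $\pi^B$ and $\pi_B$ have marginals equal to $\nu$ and $\mu$ on $B$. Moreover,
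\begin{equation}\label{eq-compare}
f_z=\int\cc\,\dd\pi_B\leq\int\cc\,\dd\pi^B,
\end{equation}
as one sees by taking $\theta_j=\mathbf 1_{V_j\cap B}$ for $x_j\in B$. As in \eqref{eq-grad}, for almost every $\bx$,
\begin{equation}\label{eq-gradloc}
\nabla_jf_z=\int_{X\times\{x_j\}}\nabla_x\cc\,\dd\pi_B\ \text{ if }x_j\in B,\qquad\nabla_jf_z=0\ \text{ otherwise}.
\end{equation}

For a random quantity $Z$ depending on $z$, write
$$\A[Z]:=\frac1{N\vv_R}\,\E\int Z\,\dd\nu(z).$$
Since $\nu(B(y,R))=(1+o(1))\vv_R$ uniformly in $y$, Fubini's theorem shows that
\begin{equation}\label{eq-fubini}
\A\Big[\int_B\Phi\,\dd\nu\Big]\leq\frac2N\,\E\int\Phi\,\dd\nu
\end{equation}
for every random $\Phi\geq0$ not depending on $z$. The same holds with $\mu$ in place of $\nu$. By Theorem \ref{thm-mean} and \eqref{eq-compare},
\begin{equation}\label{eq-mom}
\A\Big[\int(1+\dist^p)\,\dd\pi^B\Big]\lesssim1,\qquad\A\Big[\int\dist^2\,\dd\pi_B\Big]\lesssim1.
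\end{equation}
We also need the cutoffs
$$\chi:=\min\big(1,R^{-1/2}\dist(\cdot,X\setminus B)\big),\qquad\uchi(y,x):=\min(\chi(y),\chi(x)).$$
Below, $\alpha>0$ denotes an exponent depending only on $p$. The implied constants do not depend on $R$.

\begin{lemma}\label{lem-layer}
We have $\A\big[\int(1-\uchi)(1+\cc)\,\dd\pi^B\big]\lesssim R^{-\alpha}$.
\end{lemma}

\begin{proof}
Consider a pair $(y,Ty)$ of length $\ell$. If it has an entry in $B$ and $\uchi<1$, then $|\dist(z,y)-R|\leq\sqrt R+\ell$. The centers $z$ for which this happens have measure
$$\lesssim\vv_R\min\big(1,(\sqrt R+\ell)/R\big)\leq\vv_R\big(R^{-1/2}+(\ell/R)^{p-2}\big).$$
Integrate against $(1+\ell^2)\,\dd\nu(y)$ and use Theorem \ref{thm-mean}.
\end{proof}

The next lemma says that the local plan almost satisfies the optimality condition $\gamma=0$ of the global one. Note that for $\pi_B$-almost every pair with $\uchi>0$, the second entry is one of the $x_j$, so that $\gamma$ is defined.

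\begin{lemma}\label{lem-gap}
We have $\A\big[\int\uchi\,\gamma\,\dd\pi_B\big]\lesssim R^{-\alpha}$.
\end{lemma}

\begin{proof}
Put $t:=\sqrt R$, $u:=P_t\varphi$, $w:=\varphi-u$ and $\fh:=M|\nabla u|$. Theorem \ref{thm-mean} and the spectral theorem give
\begin{equation}\label{eq-hw}
\E\|\fh\|_2^2\lesssim t^{1-p/2}N,\qquad\E\|w\|_2^2\leq t\,\E\|\ell\|_2^2\lesssim tN.
\end{equation}
For a function $f$ on $X$, let $f^*(x_j):=\int_{V_j}f\,\dd\nu$. By Jensen's inequality, $\int|f^*|^q\,\dd\mu\leq\|f\|_q^q$ for $q\geq1$. We have $\psi_j=(\varphi+\ell^2/2)^*(x_j)$. So with $\widetilde w:=(w+\ell^2/2)^*$ and $x=x_j$,
$$\gamma(y,x)=\cc(y,x)+w(y)-\widetilde w(x)+u(y)-u^*(x).$$
It follows that
$$\uchi\,\gamma=\uchi\,\cc+\big[\chi(y)w(y)-\chi(x)\widetilde w(x)\big]+\mathcal Q,$$
where $|\mathcal Q|\leq\mathcal Q_1+\mathcal Q_2+\mathcal Q_3$ with
\begin{align*}
\mathcal Q_1&:=\mathbf 1_B(y)\mathbf 1_B(x)\,|u(y)-u^*(x)|,\\
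\mathcal Q_2&:=|\chi(x)-\chi(y)|\,\big(\mathbf 1_B(y)|w(y)|+\mathbf 1_B(x)|w^*(x)|\big),\\
\mathcal Q_3&:=|\chi(x)-\chi(y)|\,\mathbf 1_B(x)\,(\ell^2)^*(x).
\end{align*}
The square bracket has the same integral for $\pi_B$ and $\pi^B$, because their marginals agree on $B$. Also $\gamma=0$ almost everywhere for $\pi^B$. Let $\tau:=\pi_B+\pi^B$. Using \eqref{eq-compare}, we get
$$\int\uchi\,\gamma\,\dd\pi_B\leq\int(1-\uchi)\,\cc\,\dd\pi^B+\int(\mathcal Q_1+\mathcal Q_2+\mathcal Q_3)\,\dd\tau.$$
The first term is handled by Lemma \ref{lem-layer}. For the others, we use that the marginals of $\tau$ on $B$ are $2\nu$ and $2\mu$, together with \eqref{eq-fubini}, \eqref{eq-mom} and \eqref{eq-hw}.

By (G2),
$$|u(y)-u^*(x_j)|\lesssim\int_{V_j}\big(\dist(y,x_j)+\ell(y')\big)\big(\fh(y)+\fh(y')\big)\,\dd\nu(y').$$
The Cauchy--Schwarz inequality gives $\A[\int\mathcal Q_1\,\dd\tau]\lesssim t^{(2-p)/4}$.

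Next, $|\chi(x)-\chi(y)|\leq R^{-1/2}\dist(x,y)$. The same inequality gives $\A[\int\mathcal Q_2\,\dd\tau]\lesssim(t/R)^{1/2}$.

Finally, $|\chi(x)-\chi(y)|\leq(\dist(x,y)^2/R)^{1-2/p}$, since $|\chi(x)-\chi(y)|\leq1$ and $p\leq4$. H\"older's inequality with exponents $p/(p-2)$ and $p/2$ gives $\A[\int\mathcal Q_3\,\dd\tau]\lesssim R^{-(1-2/p)}$.

As $t=\sqrt R$, each of the three bounds is a negative power of $R$.
\end{proof}

\begin{lemma}\label{lem-tv}
We have $\lim_{R\to\infty}\limsup_{n\to\infty}\A\big[\int\cc\,\dd|\pi^B-\pi_B|\big]=0$.
\end{lemma}

\begin{proof}
By \eqref{eq-compare}, $\int\cc\,\dd|\pi^B-\pi_B|\leq2\int\cc\,\dd(\pi^B-\pi_B)_+$. By \eqref{eq-mom} and H\"older's inequality, it suffices to prove the statement for the total mass of $(\pi^B-\pi_B)_+$. The part with $y\notin B$ is covered by Lemma \ref{lem-layer}. The part with $y\in B$ has mass
$$Z:=\pi_B\{(y,x):\ y\in B,\ x\neq Ty\}.$$

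Fix $A\geq1$ and $\eta>0$. Let $S$ be the set of points $y$ such that $\ell(y)\leq A$ and such that some $x_j\neq Ty$ satisfies $\dist(y,x_j)\leq A$ and $\gamma(y,x_j)\leq\eta$. By Lemma \ref{lem-slab},
$$\E\,\nu(S)\leq C_A\,\eta\,\E\sum_{r_{ij}\leq2A}r_{ij}^{-1}\leq C_A'\,\eta N,$$
because $\rho_2$ is bounded and $D\geq2$.

Almost every pair counted in $Z$ is of one of the following kinds:
\begin{enumerate}
\item $\dist(y,x)>A$ or $\ell(y)>A$;
\item $\dist(y,X\setminus B)\leq\sqrt R+A$;
\item $\uchi(y,x)=1$ and $\gamma(y,x)>\eta$;
\item $y\in S$.
\end{enumerate}
We use Markov's inequality for the first kind, the volume of a shell for the second, Lemma \ref{lem-gap} for the third and \eqref{eq-fubini} for the last. This gives
$$\limsup_{n\to\infty}\A[Z]\lesssim A^{-2}+\frac{\sqrt R+A}R+\frac{R^{-\alpha}}\eta+C_A'\,\eta.$$
Let $R\to\infty$, then $\eta\to0$, and then $A\to\infty$.
\end{proof}

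\begin{proof}[End of the proof of Theorem \ref{thm-approx}]
By Fubini's theorem,
$$(1+o(1))F=\frac1{\vv_R}\int\Big(\int_{B\times X}\cc\,\dd\pi^B\Big)\dd\nu(z),$$
with $o(1)$ uniform in $\bx$. Since $\uchi=0$ when $y\notin B$, we deduce from \eqref{eq-compare} that
$$\frac1N\,\E|F-F_R|\leq\A\Big[\int\cc\,\dd|\pi^B-\pi_B|\Big]+\A\Big[\int(1-\uchi)\,\cc\,\dd\pi^B\Big]+o(1).$$

For $x_j\in B$, both measures give mass one to $X\times\{x_j\}$, and $|\nabla_x\cc|^2=2\cc$. By \eqref{eq-grad}, \eqref{eq-gradloc} and the Cauchy--Schwarz inequality,
$$\sum_{x_j\in B}|\nabla_jF-\nabla_jf_z|^2\leq4\int\cc\,\dd|\pi^B-\pi_B|.$$
Furthermore,
$$\nabla_jF-\nabla_jF_R=\frac1{\vv_R}\int_{B(x_j,R)}(\nabla_jF-\nabla_jf_z)\,\dd\nu(z)+o(1)\nabla_jF.$$
Squaring and summing over $j$ gives
$$\frac1N\,\E|\nabla F-\nabla F_R|^2\lesssim\A\Big[\int\cc\,\dd|\pi^B-\pi_B|\Big]+o(1).$$
Lemmas \ref{lem-layer} and \ref{lem-tv} complete the proof.
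\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Put $Y_n:=(F-\E(F))/\sqrt N$ and $Y_{n,R}:=(F_R-\E(F_R))/\sqrt N$. By Theorem \ref{thm-approx} and inequality \eqref{eq-P} applied to $F-F_R$, there are numbers $\epsilon_R\to0$ such that
$$\limsup_{n\to\infty}\frac{|\E(F)-\E(F_R)|}N\leq\epsilon_R,\qquad\limsup_{n\to\infty}\E\big((Y_n-Y_{n,R})^2\big)^{1/2}\leq\epsilon_R.$$
By Proposition \ref{prop-local}, every limit point of $\E(F)/N$ lies within $\epsilon_R$ of $a_R$. Likewise, every limit point of $\Var(Y_n)^{1/2}$ lies within $\epsilon_R$ of $s_R$. Hence the limits $a:=\lim a_R$ and $s:=\lim s_R$ exist, and
$$\E(F)/N\to a,\qquad\Var(F)/N\to s^2.$$
They depend only on $d$, and they are positive by Theorems \ref{thm-mean} and \ref{thm-var}.

For real $\xi$, we have
$$\limsup_{n\to\infty}\big|\E(e^{i\xi Y_n})-e^{-\xi^2s_R^2/2}\big|\leq|\xi|\,\epsilon_R.$$
Letting $R\to\infty$ shows that $Y_n\to\mathcal N(0,s^2)$ in law. All moments converge by Theorem \ref{thm-var}. Since $F=\frac12nN\oW_n$, the theorem holds with $m_d:=2a$ and $\sigma_d:=2s$.
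\end{proof}

\section{Remark on the constants and on other ensembles}

By \eqref{eq-const}, the two constants are expressed through the infinite Ginibre process on $\C^d$ of intensity one:
$$m_d=\lim_{R\to\infty}\frac{2\,\E_\infty(f_0^\infty)}{\vv_R},\qquad\sigma_d^2=\lim_{R\to\infty}\frac4{\vv_R^2}\int_{\C^d}\Cov_\infty(f_0^\infty,f_w^\infty)\,\dd w.$$
We do not have a closed formula for either of them, and we have not proved a rate of convergence in Theorem \ref{thm-main}.

The argument uses that $X$ has no boundary. The finite Ginibre ensemble would require versions of the estimates of Section \ref{sec-aux} up to the edge of the disc, which we have not carried out. Independent points are not covered either. For them, inequality \eqref{eq-P} fails already for linear statistics which vary on the scale of the whole manifold.

\begin{thebibliography}{99}

\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, On optimal matchings, \emph{Combinatorica} 4 (1984).

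\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan, A PDE approach to a 2-dimensional matching problem, \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{BB} F. Barthe and C. Bordenave, Combinatorial optimization over two random point sets, \emph{S\'eminaire de Probabilit\'es XLV}, Springer, 2013.

\bibitem{Ber} R. Berman, Determinantal point processes and fermions on polarized complex manifolds: bulk universality, in \emph{Algebraic and Analytic Microlocal Analysis}, Springer, 2018.

\bibitem{BYY} B. B{\l}aszczyszyn, D. Yogeshwaran and J. E. Yukich, Limit theory for geometric statistics of point processes having fast decay of correlations, \emph{Ann. Probab.} 47 (2019).

\bibitem{BGM} B. Borda, P. Grabner and R. Matzke, Riesz energy, $L^2$ discrepancy, and optimal transport of determinantal point processes on the sphere and the flat torus, \emph{Mathematika} 70 (2024).

\bibitem{BDG} R. Butez, S. Dallaporta and D. Garc\'ia-Zelada, On the Wasserstein distance between a hyperuniform point process and its mean, preprint, 2024.

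\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, \emph{Phys. Rev. E} 90 (2014).

\bibitem{CXY} T. Cong, A. Xia and J. E. Yukich, Quantitative CLTs for geometric statistics of dependent marked point processes, arXiv:2606.27898.

\bibitem{dBL} E. del Barrio and J.-M. Loubes, Central limit theorems for empirical transportation cost in general dimension, \emph{Ann. Probab.} 47 (2019).

\bibitem{FG} A. Figalli and N. Gigli, A new transportation distance between non-negative measures, with applications to gradients flows with Dirichlet boundary conditions, \emph{J. Math. Pures Appl.} 94 (2010).

\bibitem{GHO} M. Goldman, M. Huesmann and F. Otto, Quantitative linearization results for the Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{GT} M. Goldman and D. Trevisan, Convergence of asymptotic costs for random Euclidean matching problems, \emph{Probab. Math. Phys.} 2 (2021).

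\bibitem{HK} P. Haj{\l}asz and P. Koskela, Sobolev met Poincar\'e, \emph{Mem. Amer. Math. Soc.} 145 (2000).

\bibitem{HL} M. Huesmann and T. Lebl\'e, The link between hyperuniformity, Coulomb energy, and Wasserstein distance to Lebesgue for two-dimensional point processes, preprint, 2024.

\bibitem{HS} M. Huesmann and K.-T. Sturm, Optimal transport from Lebesgue to Poisson, \emph{Ann. Probab.} 41 (2013).

\bibitem{Jal} J. Jalowy, The Wasserstein distance to the circular law, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).

\bibitem{Kri} M. Krishnapur, From random matrices to random analytic functions, \emph{Ann. Probab.} 37 (2009).

\bibitem{LY} R. Lachi\`eze-Rey and D. Yogeshwaran, Hyperuniformity and optimal transport of point processes, preprint, 2024.

\bibitem{Led} M. Ledoux, On optimal matching of Gaussian samples, \emph{Zap. Nauchn. Sem. POMI} 457 (2017).

\bibitem{Lew} J. L. Lewis, On very weak solutions of certain elliptic systems, \emph{Comm. Partial Differential Equations} 18 (1993).

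\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.

\bibitem{MM2} X. Ma and G. Marinescu, Exponential estimate for the asymptotics of Bergman kernels, \emph{Math. Ann.} 362 (2015).

\bibitem{McC} R. J. McCann, Polar factorization of maps on Riemannian manifolds, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{NS} F. Nazarov and M. Sodin, Correlation functions for random complex zeroes: strong clustering and local universality, \emph{Comm. Math. Phys.} 310 (2012).

\bibitem{Pey} R. Peyre, Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance, \emph{ESAIM Control Optim. Calc. Var.} 24 (2018).

\bibitem{Pro} M. Prod'homme, \emph{Contributions au probl\`eme du transport optimal et \`a sa r\'egularit\'e}, PhD thesis, Toulouse, 2021.

\bibitem{Wu} H. Wu, Central limit theorem for energies of determinantal point processes on complex manifolds I, arXiv:2611.31229.

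\end{thebibliography}

\end{document}
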